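\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark} \newtheorem*{remark}{Remark}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Zbar}{\overline{\mathbb{Z}}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\rd}{rd}

\title[Number fields of arbitrary degree]{Upper bounds on number fields of arbitrary degree and bounded discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is not known whether the number of number fields with discriminant at most $X$, of all degrees together, is bounded by a power of $X$. We show that only large alternating groups stand in the way. For an absolute constant $c$, at most $X^{c\log m}$ of these fields have a Galois group with no alternating composition factor of degree greater than $m$.
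\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $N(X):=\#\{K\subset\Qbar : |\Disc(K)|\le X\}$ count number fields with no restriction on the degree, and let $N_n(X)$ count those of degree $n$. One expects $N(X)$ to grow linearly, but no polynomial bound is known. Minkowski's theorem allows $n$ to be as large as a multiple of $\log X$, and by Golod and Shafarevich \cite{GS} such degrees occur. A polynomial bound on $N(X)$ therefore asks two things of a bound on $N_n(X)$: an exponent independent of $n$, and an implied constant at most exponential in $n$.

Schmidt \cite{Schmidt} obtained the exponent $(n+2)/4$. After work of Ellenberg and Venkatesh \cite{EV} and of Couveignes \cite{Couveignes}, this was brought down to $O((\log n)^2)$ by Lemke Oliver and Thorne \cite{LOT}. Lemke Oliver \cite{LO} made that bound explicit and deduced that $N(X)\le 2X^{9(\log\log X)^3}$ for $X\ge 10^6$. In the same paper he obtained a bounded exponent, with an implied constant depending on $n$, for Galois groups whose alternating composition factors have bounded degree and whose classical composition factors have bounded rank. In \cite{LOGalois} he treated one family of unbounded degree, giving an asymptotic count of the fields that are Galois over $\Q$.

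We prove a polynomial bound, in all degrees at once, whenever large alternating groups are excluded. By the Galois group of an extension we mean that of its normal closure, viewed as a permutation group on the embeddings.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. For all $m\ge4$ and $X\ge1$, there are at most $X^{c\log m}$ number fields $K$, of all degrees together, such that $|\Disc(K)|\le X$ and the Galois group of $K/\Q$ has no composition factor $A_k$ with $k>m$.
\end{theorem}

For example, taking $m=8$, a single power of $X$ bounds the number of all fields whose Galois groups are built from cyclic groups, sporadic groups, and groups of Lie type of any rank.

Theorem \ref{thm:main} is deduced from a result that holds over every base field and admits every Galois group. Write $\alt(K/F)$ for the product of the orders of those composition factors of the Galois group of $K/F$, counted with multiplicity, that are alternating groups of degree at least $5$.

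\begin{theorem}\label{thm:flexible}
There is an absolute constant $c$ such that the following hold for every number field $F\subset\Qbar$ and every $X\ge 1$. In each case we count extensions $K/F$ inside $\Qbar$ whose absolute discriminant satisfies $|\Disc(K)|\le X$.

1) Let $k\ge2$. There are at most $X^{c\log k}$ extensions of degree $k$. At most $X^c$ of them have a Galois group that is primitive and does not contain $A_k$.

2) Let $M\ge2$. There are at most $X^{c\log M}$ extensions, of all degrees together, with $\alt(K/F)\le M^{[K:F]}$.
\end{theorem}

The second part gives a polynomial bound for all fields whose Galois group has order at most exponential in the degree. Even in fixed degree, it removes the restriction on classical groups from the result of \cite{LO} quoted above. With no hypothesis on the group, the first part gives
\[
N_n(X)\le X^{c\log n}\quad (n\ge 2),\qquad\qquad N(X)\le X^{O(\log\log X)}\quad (X\ge3),
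\]
in place of the exponents $O((\log n)^2)$ of \cite{LOT} and $O((\log\log X)^3)$ of \cite{LO}.

We do not prove that $N(X)$ itself is polynomially bounded, and for the groups $A_n$ and $S_n$ our exponent is not bounded. Section \ref{sec:scope} describes an obstacle. In fixed degree, much deeper Diophantine input has recently been applied to related questions; see \cite{EGT}, where a uniform Bombieri--Lang theorem is used to count polynomials by Galois group. We use nothing of this kind. Our concern is the dependence on the degree, and throughout the paper \emph{all implied constants are absolute}.

\section{Setup for the proof}\label{sec:setup}

The method of \cite{EV,LOT} begins by choosing integers $\alpha_1,\dots,\alpha_r$ in a field $K$ of degree $n$, all of whose conjugates are at most some $H$ of size roughly $X^{1/n}$. It then records the exact values of enough polynomial invariants of this tuple to recover $K$. In \cite{LOT} these are $rn$ mixed traces of degree $d$, and the exponent is $rd$. The degree of the invariants also enters the implied constant, for instance through B\'ezout's theorem, and makes it superexponential in $n$.

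We record no invariants. Instead we record the $rn$ complex numbers $\tau(\alpha_j)$, for $\tau\colon K\hookrightarrow\CC$, each rounded to within a fixed negative power of $H$. There are only $H^{O(rn)}=X^{O(r)}$ possible records, and the problem is to show that few fields share one. This is a question of the kind answered by Fekete's theorem \cite{Fekete}: few algebraic integers have all their conjugates in a set of small capacity. We need a quantitative version in $\CC^N$ that loses no more than an exponential in $N$. It will apply when the conjugates are far apart on average over the coordinates.

For $z\in\CC^N$, write
\[
|z|_\infty:=\max_i|z_i|,\qquad \|z\|:=\Big(\frac1N\sum_{i=1}^N|z_i|^2\Big)^{1/2}\le |z|_\infty,
\]
and let $\DD(R):=\{z:|z|_\infty<R\}$. We call a finite set $\Omega\subset\CC^N$ \emph{separated} if $|\omega|_\infty\le1$ for all $\omega\in\Omega$, and $\|\omega-\omega'\|\ge 1/20$ for all distinct $\omega,\omega'\in\Omega$. We say that $z$ is \emph{within $\delta$ of $\Omega$} if $|z-\omega|_\infty\le\delta$ for some $\omega\in\Omega$. The analytic input is the following approximation result, which is proved in Section \ref{sec:approx}.

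\begin{lemma}\label{lem:approx}
There is an absolute integer $A\ge1$ with the following property. Let $\Omega\subset\CC^N$ be separated, let $\nu\ge N$ be an integer, and let $f$ be a polynomial with $|f|\le1$ on $\DD(4)$. Then there is a polynomial $Q$ of total degree at most $A\nu$ such that
\[
|f(z)-Q(z)|\le (e^A\delta)^\nu
\]
whenever $0<\delta<1$ and $z$ is within $\delta$ of $\Omega$.
\end{lemma}

Our key lemma follows from this by an interpolation determinant, in the tradition of Fekete and of Bombieri and Pila \cite{BP}. (For a different use of the determinant method in counting fields, see Chow and Dietmann \cite{CD}.) We work directly with a finite set of points, so there are no auxiliary hypersurfaces to intersect. Let $\Zbar$ be the ring of all algebraic integers.

\begin{lemma}\label{lem:fekete}
There is an absolute constant $C\ge1$ with the following property. Let $H\ge2$, and let $S\subset\Zbar^N$ be finite. Suppose that for every embedding $\iota\colon\Qbar\hookrightarrow\CC$ there is a separated set $\Omega\subset\CC^N$ such that $\iota(P)/H$ is within $H^{-C}$ of $\Omega$ for all $P\in S$. Then $\#S\le C^N$.
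\end{lemma}

\begin{proof}
Take $C=100e^{2A}$, and put $\delta=H^{-C}$. Since $C\ge 8A$ and $H\ge2$, we have
\begin{equation}\label{eq:delta}
e^A\delta\le(4H)^{-2A}.
\end{equation}
Let $T=\#S\geq 1$. List the monomials in $N$ variables by increasing total degree, and retain each one whose restriction to $S$ is not in the span of its predecessors. Polynomials interpolate every function on $S$, so we retain $T$ monomials $\mu_1,\dots,\mu_T$, of degrees $d_1\le\dots\le d_T$. By construction, every polynomial of degree less than $d_j$ agrees on $S$ with a linear combination of $\mu_1,\dots,\mu_{j-1}$.

The determinant $\Delta=\det(\mu_j(P))_{P\in S,\,j\le T}$ is a nonzero algebraic integer, so $|\iota(\Delta)|\ge1$ for some $\iota$. Fix this $\iota$ and the corresponding $\Omega$, and put $z_P=\iota(P)/H$. Then
\begin{equation}\label{eq:det}
1\le H^{d_1+\dots+d_T}\,\big|\det(\mu_j(z_P))\big|.
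\end{equation}
The spanning property of the $\mu_j$ carries over to complex polynomials on the points $z_P$. We may therefore subtract from each $\mu_j$ any polynomial of degree less than $d_j$ without changing the determinant in \eqref{eq:det}.

Let $\nu_j=\lceil d_j/A\rceil-1$, so that $A\nu_j<d_j$. If $\nu_j\ge N$, apply Lemma \ref{lem:approx} to $f=4^{-d_j}\mu_j$ with $\nu=\nu_j$, and replace $\mu_j$ by $\mu_j-4^{d_j}Q$. By \eqref{eq:delta} and the inequality $\nu_j\ge d_j/A-N$, every entry in column $j$ now has absolute value at most
\[
4^{d_j}(4H)^{2AN-2d_j}.
\]
If $\nu_j<N$, then $d_j\le AN$, and the unaltered column satisfies the same bound. Writing $\bar d$ for the average of the $d_j$ and expanding the determinant, we get $1\le T^T(4H)^{(2AN-\bar d)T}$. Hence
\[
\bar d\le 2AN+\log T.
\]

At least $T/2$ of the $\mu_j$ have degree at most $2\bar d$. On the other hand, the number of all monomials of degree at most $2\bar d$ is at most
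\[
\sum_\mu e^{(2\bar d-\deg\mu)/4}=e^{\bar d/2}(1-e^{-1/4})^{-N}\le 5^Ne^{AN}T^{1/2}.
\]
It follows that $T\le4\cdot25^Ne^{2AN}\le C^N$.
\end{proof}

We will apply Lemma \ref{lem:fekete} to two kinds of points. The point $(\alpha_1,\dots,\alpha_r)\in\Zbar^r$ has $n$ conjugates, and there is room to separate them once $r$ is a large multiple of $\log n$. Alternatively, we may assemble all the conjugates of all the $\alpha_j$ into a single point of $\Zbar^{rn}$, on which the Galois group $G$ acts by permuting coordinates. If $|G|\le4^n$ and every nontrivial element of $G$ moves at least a third of the coordinates, then the conjugates of this point can be separated with $r$ bounded. This is the source of our bounded exponents.

\section{Polynomial approximation near a separated set}\label{sec:approx}

In this section we prove Lemma \ref{lem:approx}. We follow Bombieri's method \cite{Bombieri} of constructing polynomials by solving a $\bar\partial$-equation with a singular weight. The weight begins as a quadratic with a logarithmic pole inserted at each point of $\Omega$, a device familiar from interpolation theory \cite{BOC}. We must take care over the two norms. Separation is measured by $\|\cdot\|$, but $f$ is bounded only on a polydisc, and simply comparing the norms would lose a factor $\sqrt N$ for each order of vanishing. We avoid this by building both norms into the poles.

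\begin{lemma}\label{lem:weight}
There is an absolute constant $B>0$ such that, for every separated set $\Omega\subset\CC^N$, there is a plurisubharmonic function $u$ on $\CC^N$ with the following properties:
\begin{itemize}
\item $u\le B$ on $\DD(3)$, and $u\ge-B$ outside $\DD(2)$;
\item $u(z)=8B\log(|z|_\infty/3)$ outside $\DD(4)$;
\item $u(z)\le2\log|z-\omega|_\infty+O(1)$ near each $\omega\in\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta=1/60$ and $B=16/\eta^2$. Let $\psi(s)=1+s$ for $s\le0$ and $\psi(s)=e^s$ for $s\ge0$, so that $\psi$ is convex and increasing. For $\omega\in\Omega$, set
\[
t_\omega(z)=\max\Big\{\frac{\|z-\omega\|^2}{\eta^2},\ \frac{|z-\omega|_\infty^2}{25}\Big\},
\qquad
\ell_\omega(z)=\frac{\|z\|^2-\|z-\omega\|^2}{\eta^2}.
\]
The function $\log t_\omega$ is plurisubharmonic, and hence so is $\psi(\log t_\omega)$. The function $\ell_\omega$ is real affine, and $|\ell_\omega|\le9/\eta^2$ on $\DD(4)$. For $z\in\DD(4)$, define
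\[
u_0(z)=
\begin{cases}
\ell_\omega(z)+\psi(\log t_\omega(z)) & \text{if $\|z-\omega\|<3\eta/2$ for some $\omega\in\Omega$},\\
\|z\|^2/\eta^2 & \text{if $\|z-\omega\|>\eta$ for all $\omega\in\Omega$}.
\end{cases}
\]
In the first case $\omega$ is unique, since $3\eta=1/20$. The second term in the maximum defining $t_\omega$ is less than $1$ on $\DD(4)$. So where both cases apply we have $t_\omega(z)=\|z-\omega\|^2/\eta^2>1$, and the two formulas agree. Both cases describe open sets, and therefore $u_0$ is plurisubharmonic on $\DD(4)$.

In the first case $t_\omega\le9/4$, so $u_0\le B$ throughout $\DD(4)$. If $|z|_\infty\ge2$, then $|z-\omega|_\infty\ge1$ and $t_\omega(z)\ge1/25$ for all $\omega$, so that $u_0(z)\ge-9/\eta^2-3\ge-B$. Also $t_\omega(z)\le|z-\omega|_\infty^2/\eta^2$, which gives the required behavior near $\omega$.

Finally, let $w(z)=8B\log(|z|_\infty/3)$. Then $w<-B$ when $|z|_\infty\le5/2$, and $w>B$ when $|z|_\infty\ge7/2$. We set $u=u_0$ for $|z|_\infty<5/2$, $u=\max\{u_0,w\}$ for $2<|z|_\infty<4$, and $u=w$ for $|z|_\infty>7/2$. These definitions agree on their overlaps, and $u$ has the stated properties.
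\end{proof}

We use H\"ormander's estimate in the following form \cite[Theorem 4.4.2]{Hormander}. Here $|z|$ is the usual Euclidean norm, $|g|^2$ is the sum of the squared absolute values of the coefficients of $g$, and integrals are taken with respect to Lebesgue measure.

\begin{theorem}[H\"ormander]\label{thm:hormander}
Let $\varphi$ be plurisubharmonic on $\CC^N$, and let $g$ be a smooth $(0,1)$-form with $\bar\partial g=0$ and $\int|g|^2e^{-\varphi}<\infty$. Then there is a locally square integrable function $v$ with $\bar\partial v=g$ and
\[
\int_{\CC^N}\frac{|v|^2e^{-\varphi}}{(1+|z|^2)^2}\le\int_{\CC^N}|g|^2e^{-\varphi}.
\]
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
Choose a smooth function $\chi_0\colon\CC\to[0,1]$ that equals $1$ for $|\zeta|\le3$, is supported in $|\zeta|<4$, and satisfies $|\partial\chi_0/\partial\bar\zeta|\le1$. Put $\chi(z)=\prod_i\chi_0(z_i)$ and $g=\bar\partial(\chi f)=f\,\bar\partial\chi$. Then $g$ is supported in $\DD(4)\setminus\DD(3)$, and $|g|^2\le N$. Apply Theorem \ref{thm:hormander} with $\varphi=2\nu u$, where $u$ is given by Lemma \ref{lem:weight}. Since $\nu\ge N$, we obtain $v$ with $\bar\partial v=g$ and
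\begin{equation}\label{eq:L2}
\int_{\CC^N}\frac{|v|^2e^{-2\nu u}}{(1+|z|^2)^2}\le N(16\pi)^Ne^{2B\nu}=e^{O(\nu)}.
\end{equation}
After changing $v$ on a null set, the function $Q=\chi f-v$ is entire.

Outside $\DD(4)$ we have $Q=-v$. By \eqref{eq:L2} and the mean value inequality, $|Q(z)|/|z|^{8B\nu+2}$ is bounded as $|z|\to\infty$. Thus $Q$ is a polynomial of degree at most $8B\nu+2$.

On $\DD(3)$ we have $v=f-Q$, which is holomorphic. By \eqref{eq:L2}, the function $|v|^2|z-\omega|^{-4\nu}$ is integrable near each $\omega\in\Omega$. This forces $v$ to vanish at $\omega$ to order greater than $2\nu-N\ge\nu$. Moreover, \eqref{eq:L2} gives
\[
\int_{\DD(3)}|v|^2\le(1+9N)^2e^{2B\nu}e^{O(\nu)}=e^{O(\nu)},
\]
so the mean value inequality on polydiscs of radius $1$ shows that $|v|\le e^{O(\nu)}$ on $\DD(2)$. Since $\omega+\DD(1)\subset\DD(2)$, the Schwarz lemma on complex lines through $\omega$ yields $|v(z)|\le e^{O(\nu)}|z-\omega|_\infty^\nu$ for $|z-\omega|_\infty<1$. The lemma follows on taking $A$ large enough.
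\end{proof}

\section{Tuples of integers with separated conjugates}

We now construct the points to which Lemma \ref{lem:fekete} will be applied. Write $\rd(K)=|\Disc(K)|^{1/[K:\Q]}$ for the root discriminant. We first show that the conjugates of an integer of $K$ can be prescribed up to an error $O(\rd(K))$. With a constant depending on the degree, this follows from the bound on reduced bases in \cite{BSTTTZ}. The analogue for the Euclidean norm is due to Bayer-Fluckiger \cite{BF}. We need the supremum norm, and we use Poisson summation in the spirit of Banaszczyk \cite{Banaszczyk}.

\begin{lemma}\label{lem:covering}
Let $K$ be a number field. For each $\tau\colon K\hookrightarrow\CC$ let $y(\tau)\in\CC$, and suppose that $y(\bar\tau)=\overline{y(\tau)}$. Then there is an $\alpha\in\mathcal O_K$ with $|\tau(\alpha)-y(\tau)|\le10^6\rd(K)$ for every $\tau$.
\end{lemma}

\begin{proof}
Let $n=[K:\Q]$, and identify $K\otimes\R$ with $\R^n$ by taking real and imaginary parts at the complex places. The lattice dual to $\mathcal O_K$ consists of one vector $\xi$ for each $\beta$ in the inverse different. Its component is $\tau(\beta)$ at a real place and $2\overline{\tau(\beta)}$ at a complex place.

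Let $L=25^4\rd(K)$ and $\Pi(x)=\prod_{i=1}^n(1+x_i^2)$. Using $1+a^2\ge|a|$ at the real places and $(1+a^2)(1+b^2)\ge a^2+b^2$ at the complex places, we find for $\xi\ne0$ that
\begin{equation}\label{eq:norm}
\Pi(L\xi)\ge L^n|\mathrm{N}_{K/\Q}(\beta)|\ge L^n/|\Disc(K)|=25^{4n}.
\end{equation}
In particular, some coordinate of $L\xi$ exceeds $1$ in absolute value, so the cubes of side $1$ centered at the points $L\xi$ are disjoint. On the cube centered at $L\xi$ we have $\Pi(x)\le2^n\Pi(L\xi)$. Hence
\begin{equation}\label{eq:packing}
\sum_\xi\Pi(L\xi)^{-3/4}\le2^n\Big(\int_\R(1+x^2)^{-3/4}\,dx\Big)^n\le12^n.
\end{equation}

The function $h(x)=\prod_i\max\{0,1-|x_i|\}$ has $\hat h(0)=1$ and $0\le\hat h\le2^n/\Pi$. By \eqref{eq:norm} and \eqref{eq:packing},
\[
\sum_{\xi\ne0}\hat h(L\xi)\le2^n\cdot25^{-n}\cdot12^n<1.
\]
Thus the continuous periodic function $y\mapsto\sum_{\alpha\in\mathcal O_K}h((\alpha-y)/L)$ has an absolutely convergent Fourier series whose constant term outweighs all the others together. It therefore vanishes nowhere, so some $\alpha$ is within $L$ of $y$ in every real coordinate. Since $\sqrt2\cdot25^4<10^6$, we are done.
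\end{proof}

\begin{remark}
Applied in a class field tower, Lemma \ref{lem:covering} gives fields of arbitrarily large degree whose rings of integers have bounded covering radius in the supremum norm. The exponent $\nu_\infty$ studied in \cite{BCDHM} is therefore $0$.
\end{remark}

We choose the values to be approximated at random, much as Cameron, Neumann, and Saxl \cite{CNS} find subsets with trivial stabilizer in a primitive group.

\begin{lemma}\label{lem:separate}
Let $K/F$ be an extension of number fields. Let $(t_1,\dots,t_s)$ be a tuple of distinct $F$-embeddings $K\hookrightarrow\Qbar$, and let $\mathcal T$ be its orbit under $\Gal(\Qbar/F)$. Suppose that any two distinct members of $\mathcal T$ differ in at least $s/3$ positions. Let $r\ge1$ be an integer with $rs\ge384\log\#\mathcal T$, and let $H\ge10^8\rd(K)$.

Then there are $\alpha_1,\dots,\alpha_r\in\mathcal O_K$ for which the points
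\[
P_{\mathbf u}=\big(u_i(\alpha_j)\big)_{i\le s,\ j\le r}\in\Zbar^{rs},\qquad \mathbf u=(u_1,\dots,u_s)\in\mathcal T,
\]
satisfy
\[
|\iota(P_{\mathbf u})|_\infty\le\tfrac34H\quad\text{and}\quad\|\iota(P_{\mathbf u})-\iota(P_{\mathbf u'})\|\ge\tfrac2{25}H
\]
for every $\iota\colon\Qbar\hookrightarrow\CC$ and all $\mathbf u\ne\mathbf u'$.
\end{lemma}

\begin{proof}
For each embedding $\tau\colon K\hookrightarrow\CC$, fix $b(\tau)$ so that $b(\tau)=0$ if $\tau$ is real and $b(\tau)=-b(\bar\tau)=\pm1$ otherwise. For each archimedean place $\{\tau,\bar\tau\}$ of $K$ and each $j\le r$, choose an independent uniformly random sign $a_j(\tau)=a_j(\bar\tau)$. Put $y_j(\tau)=a_j(\tau)+b(\tau)\sqrt{-1}$. If $\tau\ne\tau'$, then $|y_j(\tau)-y_j(\tau')|\ge2$ with probability at least $1/2$. Indeed, the imaginary parts differ by $2$ when $\tau'=\bar\tau$, and otherwise the real parts are independent.

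Fix $\iota$ and $\mathbf u\ne\mathbf u'$, and consider the pairs $(\iota u_i,\iota u_i')$ with $u_i\ne u_i'$. There are at least $s/3$ of them. Each involves at most two places of $K$, and each place is involved in at most four of them. We may therefore greedily select at least $s/24$ pairs, no two of which involve a common place. Letting $j$ vary as well, we obtain $q\ge rs/24$ independent events $|y_j(\iota u_i)-y_j(\iota u'_i)|\ge2$, each of probability at least $1/2$. By Hoeffding's inequality, more than $q/4$ of them occur, except with probability at most $e^{-q/8}\le(\#\mathcal T)^{-2}$. When they do,
\begin{equation}\label{eq:far}
\big\|\big(y_j(\iota u_i)-y_j(\iota u_i')\big)_{i,j}\big\|\ge\frac2{\sqrt{96}}>\frac15.
\end{equation}
So for fixed $\iota$, the inequality \eqref{eq:far} holds for all $\mathbf u\neq\mathbf u'$ with probability at least $1/2$.

Because $\mathcal T$ is stable under $\Gal(\Qbar/F)$, this event depends on $\iota$ only through the place of $F$ that $\iota$ induces. It involves only the signs attached to places of $K$ above that place. The events for the different places of $F$ are thus independent, and some choice of signs satisfies all of them.

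By Lemma \ref{lem:covering}, there are $\alpha_j\in\mathcal O_K$ with $|\tau(\alpha_j)-\frac H2y_j(\tau)|\le H/100$ for all $\tau$. These have the required properties, since $\frac{\sqrt2}2+\frac1{100}<\frac34$ and $\frac1{10}-\frac2{100}=\frac2{25}$.
\end{proof}

\section{Bounds on the number of extensions}

Minkowski's bound shows that a field of degree $n\ge2$ over $\Q$ with discriminant at most $X$ has $n\le3\log X$. So whenever there is such a field to count, a factor $e^{O(n)}$ may be absorbed into $X^{O(1)}$, and we do this without comment. We also use the standard inequalities $\rd(K')\le\rd(K)$ for $K'\subset K$ and $\rd(K_1K_2)\le\rd(K_1)\rd(K_2)$.

We require three facts about primitive groups, due respectively to Praeger and Saxl \cite{PS}, Pyber and Shalev \cite{PySh}, and Liebeck and Saxl \cite{LS}. The last two depend on the classification of finite simple groups.

\begin{theorem}[Praeger--Saxl, Pyber--Shalev, Liebeck--Saxl]\label{thm:groups}
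Let $k\ge2$.

1) A primitive subgroup of $S_k$ not containing $A_k$ has order less than $4^k$.

2) There are at most $k^{O(\log k)}$ conjugacy classes of primitive subgroups of $S_k$.

3) Suppose that a primitive group $G\subset S_k$ has a nontrivial element moving fewer than $k/3$ points. Then $(A_d)^j\subset G\subset S_d\wr S_j$ for some $d\ge5$ and $j\ge1$, and the action is the product action on $j$-tuples of $\ell$-element subsets of $\{1,\dots,d\}$. Here $1\le\ell\le d/2$ and $k=\binom d\ell^j$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:flexible}, part 1]
Let $n=k[F:\Q]$, $H=10^8X^{1/n}$, and $\delta=H^{-C}$, with $C$ as in Lemma \ref{lem:fekete}. Let $\Lambda$ be the set of points of $\delta\Z[\sqrt{-1}]$ in the closed unit disc. Every complex number of absolute value at most $3/4$ can be rounded to a point of $\Lambda$ with error at most $\delta$, and
\begin{equation}\label{eq:grid}
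(\#\Lambda)^n\le(3/\delta)^{2n}=X^{O(1)}.
\end{equation}

\emph{All extensions of degree $k$.} Let $r=\lceil384\log k\rceil$. For each field $K$ being counted, apply Lemma \ref{lem:separate} with $s=1$ and with $t_1$ the inclusion. This gives a point $P_K=(\alpha_1,\dots,\alpha_r)\in\mathcal O_K^r$ with $k$ distinct conjugates over $F$. Its coordinates therefore generate $K$ over $F$.

For each $\sigma\colon F\hookrightarrow\CC$, choose an extension $\iota$ of $\sigma$ to $\Qbar$, and consider the $k$ points $\iota(P')/H$, where $P'$ runs over the conjugates of $P_K$ over $F$. This set depends only on $\sigma$. Rounding its coordinates gives a set $\Omega_\sigma$ of $k$ points of $\Lambda^r$, which is separated because $\frac2{25}-2\delta\ge\frac1{20}$. We call $(\Omega_\sigma)_\sigma$ the \emph{record} of $K$. By \eqref{eq:grid}, there are at most $(\#\Lambda)^{rn}=X^{O(r)}$ records.

Let $S$ be the set of points $P_K$ for the fields with a given record; it is finite by Hermite's theorem. For every $\iota$ and every $P\in S$, the point $\iota(P)/H$ is within $\delta$ of $\Omega_\sigma$, where $\sigma=\iota|_F$. Lemma \ref{lem:fekete} gives $\#S\le C^r$. Since $P_K$ determines $K$, there are $X^{O(r)}=X^{O(\log k)}$ fields in all.

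\smallskip
We turn to primitive groups $G$ not containing $A_k$, which we divide into two classes.

\smallskip
\emph{Groups whose nontrivial elements all move at least $k/3$ points.} By Theorem \ref{thm:groups}(2), we may fix $G\subset S_k$ at the cost of a factor $X^{O(1)}$. For each $K$ with this group, order its $F$-embeddings as $t_1,\dots,t_k$ so that the Galois group acts on the indices as $G$. By transitivity, we may arrange that $t_1$ is the inclusion. Apply Lemma \ref{lem:separate} to this tuple, with $s=k$ and $r=600$. Its hypotheses hold by our assumption on $G$ and because $\#\mathcal T=|G|<4^k$.

We obtain a point $P_K=(t_i(\alpha_j))_{i,j}\in\Zbar^{rk}$, whose conjugates over $F$ arise by letting $G$ permute the index $i$. These conjugates are distinct, so the $\alpha_j$ do not all lie in $F$. As $K/F$ has no intermediate fields, the $\alpha_j$ generate $K$, and $P_K$ again determines $K$.

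For each $\sigma\colon F\hookrightarrow\CC$, choose an extension $\iota$ and round the single point $\iota(P_K)/H$ to a point $\omega_\sigma\in\Lambda^{rk}$. Take $(\omega_\sigma)_\sigma$ as the record of $K$. There are at most $(\#\Lambda)^{rn}=X^{O(1)}$ records. Permuting coordinates preserves both of our norms, so the orbit $\Omega_\sigma=G\omega_\sigma$ is separated, and $\iota'(P_K)/H$ is within $\delta$ of $\Omega_\sigma$ for every extension $\iota'$ of $\sigma$. By Lemma \ref{lem:fekete}, at most $C^{rk}=X^{O(1)}$ fields share a record. This class therefore contributes $X^{O(1)}$ fields.

\smallskip
\emph{The remaining groups.} These are described by Theorem \ref{thm:groups}(3), with $(\ell,j)\ne(1,1)$. As in work of Bhargava \cite{Bhargava} and in \cite{LO}, we pass to a field of smaller degree with the same normal closure.

Let $\Sigma$ be the disjoint union of $j$ copies of $\{1,\dots,d\}$. The group $G$ acts faithfully on $\Sigma$. It also acts transitively, since primitivity forces it to permute the copies transitively. Let $K'$ be the fixed field of the stabilizer of a point $x\in\Sigma$. Its degree over $F$ is $k'=dj$, and $k'\le2\sqrt k$. Indeed, $k\ge\binom d2\ge d^2/4$ if $j=1$, and $k\ge d^j\ge(dj)^2/4$ if $j\ge2$.

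The points of the degree $k$ action may be identified with the subsets of $\Sigma$ meeting each copy in $\ell$ points. There are two such subsets $Y_1,Y_2$ with $Y_1\setminus Y_2=\{x\}$, and an element stabilizing both must fix $x$. Thus $K'$ lies in the compositum of two conjugates of $K$. It follows that $\rd(K')\le\rd(K)^2$, and so $|\Disc(K')|\le X^{2k'/k}$. Conversely, $K$ is the fixed field of the stabilizer of a set of $F$-embeddings of $K'$, so each $K'$ arises from at most $2^{k'}$ fields $K$. By the bound already proved for all extensions of degree $k'$, this class contributes at most
\[
\sum_{5\le k'\le2\sqrt k}2^{k'}X^{O((k'\log k')/k)}=X^{O(1)}
\]
fields.
\end{proof}

As in \cite{Schmidt,LO}, we reach a general extension through a tower of primitive steps. A step with group $A_k$ or $S_k$ costs a factor $\log k$ in the exponent, yet it may contribute little or nothing to $\alt(K/F)$. The next lemma shows that in this case the step either comes from a smaller field or lies in the normal closure of the field below it.

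\begin{lemma}\label{lem:step}
Let $E/F$ be an extension of number fields of degree $f$, and let $k\ge2$, $a\ge0$, and $X\ge1$. The number of degree $k$ extensions $K/E$ with no intermediate fields that satisfy
\[
|\Disc(K)|\le X\quad\text{and}\quad\alt(K/F)\le e^a\alt(E/F)
\]
is at most $X^{O(1+a/(kf))}$.
\end{lemma}

\begin{proof}
By part 1 of Theorem \ref{thm:flexible}, we may assume that $k\ge7$ and count only the extensions with group $A_k$ or $S_k$. Let $\widetilde E$ and $\widetilde K$ be the normal closures over $F$. Put
\[
\Gamma=\Gal(\widetilde K/F),\qquad\Gamma_1=\Gal(\widetilde K/E),\qquad U=\Gal(\widetilde K/\widetilde E),
\]
and let $\pi\colon\Gamma_1\to S_k$ be the action on the $E$-embeddings of $K$. The group $\pi(U)$ is normal in $\pi(\Gamma_1)$, so it is trivial or contains $A_k$.

Suppose first that $\pi(U)$ is trivial. Then $\pi$ factors through $\Gamma_0=\Gal(\widetilde E/E)$, a group that does not depend on $K$. Let $R$ be its kernel there, and fix a chief series $1=V_0\subset V_1\subset\cdots$ of $\Gamma_0$. If $i$ is least with $V_i\not\subset R$, then $V_i/V_{i-1}$ maps isomorphically onto the unique minimal normal subgroup $A_k$ of $\Gamma_0/R$. As $A_k$ has trivial centralizer in $S_k$, the group $R$ is the centralizer of $V_i/V_{i-1}$. Hence there are at most $\log_2|\Gamma_0|\le f^2$ possibilities for $R$. Each gives at most $k$ fields, since the subgroups of index $k$ in $A_k$ and $S_k$ are the point stabilizers. This case contributes at most $kf^2=X^{O(1)}$ fields.

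Now suppose that $\pi(U)\supset A_k$. Take a chief series $1=U_0\subset U_1\subset\cdots$ of $\Gamma$ passing through $U$, and let $i$ be least with $\pi(U_i)\ne1$; then $U_i\subset U$ and $\pi(U_i)\supset A_k$. The chief factor $U_i/U_{i-1}$ is a product $T_1\times\dots\times T_b$ of isomorphic simple groups, and it surjects onto $\pi(U_i)$. So these groups are copies of $A_k$, and $\pi$ maps one of them, say $T_1$, isomorphically onto $A_k$ and kills the rest. In particular $\Gamma_1$ normalizes $T_1$. The $b$ factors are composition factors of $U$, so $(k!/2)^b\le e^a$, and hence
\begin{equation}\label{eq:b}
bk\log k\le2a.
\end{equation}

The group $\Gamma$ permutes the $b$ factors transitively, so the normalizer $\Gamma'$ of $T_1$ has index $b$. Its fixed field $E'$ is a subfield of $E$ of degree $b$ over $F$. Identifying $T_1$ with $A_k$ by means of $\pi$, conjugation gives a homomorphism $\Gamma'\to\Aut(A_k)=S_k$ that extends $\pi$. Taking the appropriate point stabilizer, we obtain an extension $K'/E'$ of degree $k$ with $K=K'E$. As $[K:K']=f/b$, we have $|\Disc(K')|\le X^{b/f}$.

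There are at most $2^f$ fields $E'$ between $F$ and $E$, since each is determined by the set of $F$-embeddings of $E$ that fix it. Given $E'$, part 1 of Theorem \ref{thm:flexible} and \eqref{eq:b} bound the number of $K'$ by $X^{O((b/f)\log k)}\le X^{O(a/(kf))}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flexible}, part 2]
There is nothing to prove unless some $K\ne F$ is counted, so we may assume that $X\ge3$. It then suffices to bound the number of fields of each degree $n=[K:F]$ with $2\le n\le3\log X$.

For each such $K$, choose a maximal chain of fields $F=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_t=K$, and put
\[
n_i=[F_i:F],\qquad a_i=\Big\lceil\log\frac{\alt(F_i/F)}{\alt(F_{i-1}/F)}\Big\rceil\ge0\qquad(1\le i\le t).
\]
Then $\sum n_i\le2n$ and $\sum a_i\le n(1+\log M)$. There are at most $2^n$ choices for the sequence $(n_i)$, and then at most $2^{n(2+\log M)}$ for $(a_i)$. We may thus fix both at the cost of a factor $X^{O(\log M)}$.

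We have $|\Disc(F_i)|\le X^{n_i/n}$. Once $F_{i-1}$ has been chosen, Lemma \ref{lem:step} therefore leaves at most $X^{O((n_i+a_i)/n)}$ choices for $F_i$. The product of these bounds over $i$ is $X^{O(\log M)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K$ have degree $n$, and let $A_{k_1},\dots,A_{k_t}$ be the nonabelian alternating composition factors of its Galois group, with $5\le k_i\le m$. The product of their orders divides $n!$. The exponent of $3$ is at least $\lfloor k_i/3\rfloor\ge k_i/5$ in $|A_{k_i}|$, and at most $n/2$ in $n!$. Hence $\sum k_i\le5n/2$, and
\[
\alt(K/\Q)\le\prod_i m^{k_i}\le m^{3n}.
\]
The theorem follows from part 2 of Theorem \ref{thm:flexible} with $F=\Q$ and $M=m^3$.
\end{proof}

\section{Scope for improvement}\label{sec:scope}

Two problems remain.

The first and more important is to remove the factor $\log k$ for $A_k$ and $S_k$ from part 1 of Theorem \ref{thm:flexible}. By the tower argument above, this would prove that $N(X)\le X^{O(1)}$. Neither of our two kinds of points can achieve it. A separated subset of $\CC^r$ has only $e^{O(r)}$ elements, so the first kind needs $r\gg\log k$. For the second kind, a transposition changes only a proportion $2/k$ of the coordinates.

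There is also a more basic obstacle: the polynomial bound fails for rings with very mild singularities. Let $n$ be even, and choose a perfect matching $\mathcal M_p$ of $\{1,\dots,n\}$ for each $p\in\{2,3,5\}$. The ring
\[
\{x\in\Z^n: x_i\equiv x_j \!\!\pmod p\text{ for all $p\in\{2,3,5\}$ and }\{i,j\}\in\mathcal M_p\}
\]
has discriminant $30^n$, and each of its completed local rings at a maximal ideal is $\Z_p$ or $\Z_p[x]/(x^2-px)$. It determines the three matchings up to a simultaneous permutation. There are at least $\sqrt{(n-1)!}$ perfect matchings, so these rings fall into at least $((n-1)!)^{3/2}/n!$ isomorphism classes. For $X=30^n$ large, this exceeds $X^{c'\log\log X}$ for some $c'>0$, which has the same shape as our upper bound on $N(X)$. A polynomial bound on $N(X)$ must use some property that separates rings of integers from rings such as these.

The second problem is the value of $c$. We have made no attempt to keep it small, and the value that results from our proof is very large. For fixed $m$, the count in Theorem \ref{thm:main} is at least a constant times $X$, on account of quadratic fields, and one expects it to be asymptotic to a multiple of $X$. Proving this along the present lines would require, among other things, sharp control of the factors $e^{O(n)}$ that we have absorbed, since for fields of bounded root discriminant they are comparable to powers of $X$.

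\end{document}
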